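\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{prop}{section}
\numberwithin{equation}{section}

\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\FF{\mathbb{F}}
\newcommand\EE{\mathbb{E}}
\newcommand\Ab{\mathbf{A}}
\newcommand\Gm{\mathbb{G}_{\mathrm m}}
\newcommand\Os{\mathcal{O}}
\newcommand\Bs{\mathscr{B}}
\newcommand\Cs{\mathscr{C}}
\newcommand\Es{\mathscr{E}}
\newcommand\Ms{\mathscr{M}}
\newcommand\Xs{\mathscr{X}}
\newcommand\Ufr{\mathfrak{U}}
\newcommand\ddd{\,\mathrm{d}}
\newcommand\eps{\varepsilon}
\newcommand\Ly{\langle L,y\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
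\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Integral points on moduli spaces of point configurations]
{Integral points of bounded height on moduli spaces\\ of point configurations over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\setcounter{tocdepth}{1}

\begin{abstract}
We establish the conjectured asymptotic formula for integral points of bounded log-anticanonical height on smooth moduli spaces of $n$ points in $\PP^{d-1}$, in every dimension and over every number field. The boundary may consist of any number of determinantal divisors in disjoint sets of points. The result covers all adelic heights, all integral models and all rings of $S$-integers, and it includes equidistribution. The smallest member of the family is the split quintic del Pezzo surface.
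\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The conjecture of Manin and Peyre \cite{FMT89,Pey95} says how many rational points of bounded height a Fano variety should have. For integral points on the complement of a boundary divisor, a corresponding formula has emerged from the work of Chambert-Loir and Tschinkel \cite{CLT10}, Wilsch \cite{Wil24}, and Santens \cite{San23}.

The evidence for this formula is of two kinds. Infinite families have been treated when a group acts with a dense orbit \cite{CLT12,TBT13,San23}, or when there are enough variables for the circle method \cite{Bir62}. Outside these settings, the torsor method has settled individual examples of small dimension, such as singular quartic del Pezzo surfaces \cite{DW24,BDOW26} and a threefold \cite{Wil23}. Building on \cite{Bre02,BD24}, Bernert and Derenthal \cite{BD25} treated the split smooth quintic del Pezzo surface over number fields, with one line as the boundary. With Wilsch, they deduced equidistribution of these points at the archimedean places \cite{BDW26}.

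That surface is the moduli space of five points on $\PP^1$, and its lines are the loci where two points collide. Here, we prove the formula for $n$ points in $\PP^{d-1}$, with $d$ and $n$ arbitrary. No connected algebraic group acts nontrivially on these varieties (Lemma~\ref{lem:geometry}). Their dimension, their Picard rank, and the dimension of the Clemens complex of the boundary are all unbounded.

Let $n>d\ge2$. For $y\in\RR^n$ and $A\subset\{1,\dots,n\}$, put $y(A):=\sum_{i\in A}y_i$. The letter $I$ always denotes a subset of $\{1,\dots,n\}$ with $d$ elements. Fix rational weights $w_1,\dots,w_n$ with sum $d$ such that, for all $i$, $I$ and $A$,
\begin{equation}\label{eq:weights}
0<w_i<1,\qquad w(I)<d-1,\qquad w(A)\notin\{1,\dots,d-1\}.
\end{equation}
Equal weights have this property if $n\ge d+2$ is coprime to $d$. Generic weights close to equal ones have it whenever $n\ge d+2$ and $(d,n)\ne(2,4)$. The GIT quotient
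\[
X:=(\PP^{d-1}_K)^n/\!\!/_{w}\PGL_d
\]
over a number field $K$ is smooth and projective, of dimension $(d-1)(n-d-1)$ and Picard rank $n$. Let $D_I\subset X$ be the divisor where the points indexed by $I$ lie in a hyperplane. Let $V$ be the complement of all the $D_I$.

Choose pairwise disjoint sets $I_1,\dots,I_m$ of size $d$, which we call \emph{blocks}, and put
\[
D:=D_{I_1}+\dots+D_{I_m},\qquad U:=X\setminus D,\qquad Z:=D_{I_1}\cap\dots\cap D_{I_m}.
\]

\subsection{Heights}\label{sec:heights_intro}

Our notation is collected in Section~\ref{sec:notation}. Let $H$ be the height attached to an arbitrary adelic metric on the log-anticanonical bundle $\omega_X(D)^\vee$. Let $S$ be a set of $s<\infty$ places containing the archimedean ones.

As in \cite[\S2]{CLT10}, the metric defines a measure $\tau_{U,v}$ on $U(K_v)$ and a residue measure $\tau_{Z,v}$ on $Z(K_v)$. The latter lives on the dense open part of $Z$ along which $D$ has normal crossings. We include in it the usual factor $c_v^m$. The Tamagawa measure on $U(\Ab^S)\times X(K_S)$ is
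\begin{equation}\label{eq:tau}
\tau_H:=\rho_K^{n-m}\prod_{v\notin S}\lambda_v^{n-m}\tau_{U,v}\prod_{v\in S}\lambda_v^{n-m}\tau_{Z,v}.
\end{equation}
An explicit description is given in Section~\ref{sec:measures}.

\subsection{The main result}

Let $L_i:=d-1$ if $i$ lies in a block, and $L_i:=d$ otherwise. Put $b:=n+m(s-1)$ and
\begin{equation}\label{eq:alpha}
\alpha:=\frac{d}{(b-1)!}\int_{\Cs}e^{-\Ly}\prod_{\beta=1}^m\frac{y(I_\beta)^{s-1}}{(s-1)!}\ddd y_1\cdots\ddd y_n,
\end{equation}
where $\Cs:=\{y\in\RR^n: y(I)\ge0\text{ for all }I\}$.

\begin{theorem*}
For every continuous function $f$ of compact support on $U(\Ab^S)\times X(K_S)$, we have
\[
\sum_{\substack{P\in V(K)\\H(P)\le B}}f(P)=\left(\alpha\int f\ddd\tau_H+o(1)\right)B(\log B)^{b-1}\qquad(B\to\infty).
\]
In particular, for every separated model $\Ufr$ of $U$ of finite type over $\Os_S$,
\[
|\{P\in\Ufr(\Os_S)\cap V(K):H(P)\le B\}|=(c+o(1))\,B(\log B)^{b-1},
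\]
where $c=\alpha\,\tau_H\big(\prod_{v\notin S}\Ufr(\Os_v)\times X(K_S)\big)$. This constant is positive if $\Ufr(\Os_v)\neq\emptyset$ for all $v\notin S$.
\end{theorem*}

Section~\ref{sec:expected} shows that $b$ and $\alpha$ are the predicted invariants. Some special cases are the following.
\begin{enumerate}
\item For $(d,n,m)=(2,5,1)$, we recover the main term of \cite{BD25}, now with arbitrary heights, models and $S$, and with equidistribution at all places. The case $(2,5,2)$ is that of two intersecting lines.
\item For $d=2$, the divisor $D$ has strict normal crossings. The Theorem then covers \emph{every} sum of distinct divisors $D_I$ whose log-anticanonical class is big.
\item Gale duality \cite{DO88} identifies $X$ with a quotient of $(\PP^{n-d-1})^n$ with weights $1-w_i$, and it replaces $I$ by its complement. Hence the Theorem also applies, in this dual form, to sets $I_\beta$ with pairwise disjoint complements.
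\item The empty boundary is allowed and gives the Manin--Peyre formula for $X$.
\end{enumerate}

\begin{remark*}
For $d\ge3$, the components of $D$ may be singular, while the conjectures are usually formulated for normal crossings. Part of our result is that the singular locus contributes nothing. We do not obtain a rate of convergence. Nor do we treat general overlapping sets $I_\beta$ or other boundaries. These can be much harder: on the quintic del Pezzo surface, the smooth conic $p_{14}p_{23}=p_{12}p_{34}$ (in Pl\"ucker coordinates) leads to simultaneous factorizations of $k$, $k+1$ and $2k+1$.
\end{remark*}

\subsection{Overview of the proof}

The universal torsor of $X$ is an open subset of the cone over a Grassmannian \cite{GM82,Sko93}. We pass to the larger torsor of $d\times n$ matrices, on which the Pl\"ucker equations disappear and integrality fixes $m$ determinants. In Section~\ref{sec:torsor}, we integrate over the structure group instead of constructing a fundamental domain. This kind of averaging goes back to Siegel and Weil \cite{Wei82} and is familiar from the work of Bhargava \cite{Bha05}. It splits the count according to a vector $y\in\Cs$ that records all heights at once, in the spirit of Peyre \cite{Pey21}. For fixed $y$, we must count $n$ vectors of sizes $e^{y_i}$ in a random lattice.

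The central observation is that this count becomes linear when the vectors are ordered by size. The $d-1$ smallest are handled by the mean value formula. Every later vector ranges over a lattice, or over an affine hyperplane in a lattice if it is the largest of its block. In both cases, that lattice is generated by vectors that are no longer than the one being counted. This works on the whole cone $\Cs$, and it replaces the symmetry arguments of \cite{Bre02,BD25}.

Section~\ref{sec:restrictions} deals with two difficulties. First, the density of points on such a hyperplane is unbounded near the locus where the other vectors of the block become dependent. Proposition~\ref{prop:upper} shows that no mass collects there, uniformly up to the boundary of $\Cs$. Second, stability imposes a condition at every prime. Proposition~\ref{prop:sieve} controls the large primes by adapting the sieve of Ekedahl \cite{Eke91} and Poonen \cite{Poo03}. In Section~\ref{sec:main}, the remaining sums are Riemann sums.

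\subsection{Notation and conventions}\label{sec:notation}

Let $\Ab$ be the ring of adeles of $K$. For a finite set $T$ of places, write $\Ab=K_T\times\Ab^T$. The absolute value $|\cdot|_v$ is the module of $K_v$, and $|\cdot|$ is the idele norm. For finite $v$, let $q_v:=|\FF_v|$ and $\lambda_v:=1-q_v^{-1}$. For $v\mid\infty$, let $\lambda_v:=1$. We use Tate's self-dual measures on the $K_v$, so that $\vol(\Ab/K)=1$. The constant $c_v$ is defined by
\[
\int_{e^{-R}\le|t|_v\le1}\frac{\ddd t}{|t|_v}=c_vR+O(1)\qquad(R\ge0).
\]
For real and complex $v$, it is $2$ and $2\pi$, respectively, and there is no error term. Let $\rho_K$ be the residue of $\zeta_K$ at $1$. The ideles carry the measure $\rho_K^{-1}\prod_v\lambda_v^{-1}\mathrm dt_v/|t_v|_v$. Disintegrating it along $\log|\cdot|$ gives a measure on each level set of the norm, and the quotient of a level set by $K^\times$ has volume $1$.

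On $K_v^k$ and its exterior powers, $\|\cdot\|_v$ is the maximum norm for finite $v$, and the Euclidean length raised to the power $[K_v:\RR]$ for $v\mid\infty$. The \emph{height} of $x\in\Ab^k$ is $\|x\|:=\prod_v\|x\|_v$. We put $\Bs:=\{x\in\Ab^k:\|x\|_v\le1\text{ for all }v\}$, with $k$ clear from the context. For a matrix $x$ with columns $x_i$, let $x_A:=\bigwedge_{i\in A}x_i$, and let $p_I(x)$ be the minor with columns in $I$.

Implied constants may depend on $K$, $S$, $d$, $n$, the metric and the test function.

\section{Passage to a torsor}\label{sec:torsor}

The goal of this section is Proposition~\ref{prop:parameterization}, which expresses a smoothed counting function through random lattices.

\subsection{The torsor and the Picard group}

Let $M$ be the affine space of $d\times n$ matrices. The group
\[
G:=(\GL_d\times\Gm^n)/\Gm\cong\GL_d\times\Gm^{n-1}
\]
acts on it by $(g,t)x=(t_1^{-1}gx_1,\dots,t_n^{-1}gx_n)$. Its characters are
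\[
\chi_k(g,t)=(\det g)^{(k_1+\dots+k_n)/d}\prod_it_i^{-k_i},\qquad k\in\ZZ^n,\quad d\mid k_1+\dots+k_n.
\]
The minor $p_I$ transforms by $\chi_{e_I}$, where $e_I$ is the indicator vector of $I$.

A matrix over a field is \emph{stable} if its columns are nonzero and $\sum_{x_i\in W}w_i<\dim W$ for each nonzero proper subspace $W$. This defines an open subscheme $M^{\mathrm s}\subset M$ over $\ZZ$. By the last condition in \eqref{eq:weights}, semistable points are stable. Thus $X=M^{\mathrm s}_K/G$ is smooth and projective, and $\pi:M^{\mathrm s}_K\to X$ is a $G$-torsor (see \cite[Chapter~11]{Dol03} or \cite{Kin94}). It is locally trivial for the Zariski topology by Hilbert's Theorem~90.

We call a matrix \emph{degenerate} if $d-1$ of its columns are dependent, or if $d+1$ of its columns lie in a hyperplane. For a nondegenerate matrix, a subspace of dimension $j\le d-2$ contains at most $j$ columns, and a hyperplane contains at most $d$. So nondegenerate matrices are stable, by \eqref{eq:weights}. The degenerate locus is a union of determinantal varieties of codimension $2$, and it has $O(q^{dn-2})$ points over $\FF_q$.

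\begin{lemma}\label{lem:geometry}
\leavevmode
\begin{enumerate}
\item $\Pic X$ is the character group of $G$. The classes $[D_I]=e_I$ generate the effective cone, and $-K_X-D=L$ lies in its interior.
\item $Z$ is geometrically irreducible and unirational over $K$. The divisor $D$ has strict normal crossings on an open set meeting $Z$, and on all of $X$ if $d=2$.
\item Every action of a connected algebraic group on $X_{\overline K}$ is trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The complement of $M^{\mathrm s}$ has codimension at least $2$. Hence line bundles on $X$ correspond to characters, and their sections to semi-invariant polynomials. These are polynomials in the $p_I$, by the first fundamental theorem for $\SL_d$. The volume form $\mathrm dx$ on $M$ transforms by $\chi_{(d,\dots,d)}$, which is therefore the class of $-K_X$.

The convex hull of the $e_I$ is $\{k\in[0,1]^n:\sum k_i=d\}$, and $\sum L_i=d(n-m)$. So we need $0<L_i<n-m$. Averaging $w(I)<d-1$ over $I$ gives $d^2/n<d-1$, whence $n-m\ge n(d-1)/d>d$.

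(2) The equations $p_{I_1}=\dots=p_{I_m}=0$ define a product of determinantal hypersurfaces and an affine space, which is geometrically irreducible and rational. Its general point is nondegenerate. Indeed, any $d-1$ indices lie in a set $I$ that is not a block, and any $d+1$ indices contain such a set. Taking a basis for the columns in $I$ and zero for the others gives a point of our variety with $p_I\ne0$. The forms $\mathrm dp_{I_\beta}$ involve disjoint variables, and they are nonzero where each block has rank at least $d-1$. For $d=2$, this holds on all of $M^{\mathrm s}$.

(3) Up to scalars, $p_I$ is the only section of its class. So a connected group preserves $V$, and it multiplies each unit on $V$ by a character. If $u$ and $1-u$ are both nonconstant units, this forces $u$ to be invariant. This applies to the cross-ratios of four points after projection from $d-2$ others, and these generate the function field.
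\end{proof}

For $d=2$, an index occurring in two boundary components would give $L_i\le0$. Then $L$ is not big, which justifies item (2) after the Theorem.

\subsection{Heights and measures}\label{sec:measures}

Let $\omega_G$ be an invariant volume form on $G$ over $K$. The Tamagawa measure of $G(\Ab)$ is $\mathrm d\gamma=\rho_K^{-n}\prod_v\lambda_v^{-n}|\omega_G|_v$. For $\gamma=(g,t)$, define $y(\gamma)\in\RR^n$ by
\[
y(\gamma)_i:=\log|t_i|-\tfrac1d\log|\det g|,\qquad\text{so that}\qquad|\chi_k(\gamma)|=e^{-\langle k,y(\gamma)\rangle}.
\]

The quotient of $\mathrm dx/(p_{I_1}\cdots p_{I_m})$ by $\omega_G$ is a nowhere vanishing section of $\pi^*\omega_X(D)$. Let $h_v(x)$ be its norm at $x\in M^{\mathrm s}(K_v)$. Then $h:=\prod_vh_v$ is continuous and positive on $M^{\mathrm s}(\Ab)$, and
\begin{equation}\label{eq:height}
H(\pi(x))=h(x)=h(\gamma x)e^{\langle L,y(\gamma)\rangle}\qquad(x\in M^{\mathrm s}(K),\ \gamma\in G(\Ab)).
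\end{equation}

For $\eps=(\eps_1,\dots,\eps_m)$, let $Y_\eps\subset M$ be defined by $p_{I_\beta}=\eps_\beta$ for all $\beta$. For $\eps\in K_v^m$, let $\mu_{\eps,v}:=|\mathrm dx/(\mathrm dp_{I_1}\cdots\mathrm dp_{I_m})|_v$ be the Leray measure on the smooth part of $Y_\eps(K_v)$. On
\[
\Ms:=\pi^{-1}(U)(\Ab^S)\times M^{\mathrm s}(K_S),
\]
consider the measure
\begin{equation}\label{eq:nu}
\nu:=\rho_K^{-m}\prod_{v\notin S}\frac{\lambda_v^{-m}\ddd x_v}{|p_{I_1}\cdots p_{I_m}|_v}\prod_{v\in S}\lambda_v^{-m}c_v^m\mu_{0,v}.
\end{equation}
The product converges, since almost all factors give mass $1+O(q_v^{-2})$ to the integral points.

By definition, $\tau_{U,v}$ is the quotient of $\mathrm dx_v/(h_v|p_{I_1}\cdots p_{I_m}|_v)$ by $|\omega_G|_v$. Taking residues, $\tau_{Z,v}$ is the quotient of $c_v^m\mu_{0,v}/h_v$ by $|\omega_G|_v$. Comparing \eqref{eq:tau} with \eqref{eq:nu}, we obtain the following analogue of Salberger's description of Tamagawa measures \cite{Sal98}:
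\begin{equation}\label{eq:quotient}
\int_{\Ms}\frac{\Phi}{h}\ddd\nu=\int\left(\int_{G(\Ab)}\Phi(\gamma x)\ddd\gamma\right)\mathrm d\tau_H(\pi(x))\qquad(\Phi\ge0).
\end{equation}

\subsection{Parameterization}

A \emph{test function} is a continuous function $\Phi\ge0$ on $\Ms$ whose support is compact and contained in $\Bs^n$. Choose a lift $x_P\in M^{\mathrm s}(K)$ of each $P\in V(K)$, and define
\[
N^*(\Phi;B):=\sum_{P\in V(K)}\int_{\langle L,y(\gamma)\rangle\le\log B}\Phi(\gamma x_P)\ddd\gamma.
\]

Let $y\in\RR^n$ and $\eps\in(\Ab^\times)^m$ satisfy $|\eps_\beta|=e^{-y(I_\beta)}$. We attach a random set to these data. Mark one index in each block. Choose $g\in\GL_d(\Ab)/\GL_d(K)$ with $|\det g|=1$. For each unmarked $i$, choose $t_i\in\Ab^\times/K^\times$ with $|t_i|=e^{y_i}$. These choices are made independently, according to the invariant probability measures, and $\EE$ denotes the expectation. The marked $t_i$ are determined by $\chi_{e_{I_\beta}}(g,t)=\eps_\beta$, and they also satisfy $|t_i|=e^{y_i}$. Put
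\[
\Lambda_i:=t_i^{-1}gK^d\subset\Ab^d,\qquad\Xs:=(\Lambda_1\times\dots\times\Lambda_n)\cap Y_\eps(\Ab).
\]
Let $\Xs^\circ\subset\Xs$ be the subset on which no $p_I$ is zero, and let
\[
R(\Phi;y,\eps):=\EE\sum_{x\in\Xs^\circ}\Phi(x).
\]

\begin{prop}\label{prop:parameterization}
The number $R(\Phi;y,\eps)$ is independent of the marking, and
\[
N^*(\Phi;B)=d\int_{\substack{y\in\Cs\\\Ly\le\log B}}\int_{|\eps_\beta|=e^{-y(I_\beta)}}R(\Phi;y,\eps)\ddd\eps\ddd y_1\cdots\ddd y_n.
\]
\end{prop}

\begin{proof}
Let $G_0\subset G$ be the common kernel of the $\chi_{e_{I_\beta}}$. Then $G=G_0\times\Gm^m$, where $\Gm^m$ scales the marked columns, and $G_0\cong\GL_d\times\Gm^{n-m-1}$. Put $Y^\circ:=Y_{(1,\dots,1)}\cap\pi^{-1}(V)$. The group $G_0(K)$ acts freely on $Y^\circ(K)$, with quotient $V(K)$. Therefore,
\[
N^*(\Phi;B)=\int_{\substack{G(\Ab)/G_0(K)\\\langle L,y(\gamma)\rangle\le\log B}}\sum_{x\in Y^\circ(K)}\Phi(\gamma x)\ddd\gamma.
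\]

We disintegrate along $y=y(\gamma)$ and $\eps_\beta=\chi_{e_{I_\beta}}(\gamma)$. The fibers are translates of $G_0(\Ab)^1/G_0(K)$, where the superscript means that all characters have norm one. The Tamagawa numbers of $\GL_d$ and $\Gm$ are $1$ \cite{Wei82}. So the fibers have volume $1$ if we use $\mathrm d\eps$ and the Lebesgue measure in $y$ that is normalized by the lattice dual to $\Pic X$. That lattice has covolume $1/d$, which accounts for the factor $d$.

The unmarked coordinates define a surjective homomorphism from $\GL_d(\Ab)^1\times(\Gm(\Ab)^1)^{n-m}$ to $G_0(\Ab)^1$. Hence the invariant probability measure on a fiber is the one defining $\EE$, whatever the marking. Moreover, $\gamma Y^\circ(K)=\Xs^\circ$. Finally, any $x\in\Xs^\circ\cap\Bs^n$ satisfies
\begin{equation}\label{eq:minors}
|p_I(x)|=e^{-y(I)},\qquad|p_I(x)|_v\le1\quad\text{for all }v,
\end{equation}
by the product formula and Hadamard's inequality. So only $y\in\Cs$ contribute.
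\end{proof}

We have $R(\Phi;y,\eps)=0$ unless $|\eps_\beta|_v\le1$ for all $\beta,v$ and the component $\eps^S$ lies in a certain compact subset of $((\Ab^S)^\times)^m$, which depends only on the support of $\Phi$. We call such $\eps$ \emph{admissible}. All estimates below are uniform in admissible $\eps$.

\section{Restrictions of the counting problem}\label{sec:restrictions}

After some geometry of numbers, we discard the points at which certain columns are almost dependent (Section~\ref{sec:upper}). Then we discard those that degenerate modulo a large prime (Section~\ref{sec:sieve}). The weights $w_i$ play no role in this section, which is valid for any $n\ge d$ and any disjoint blocks.

\subsection{Adelic lattices}

A \emph{lattice} of rank $k$ is a subgroup $\Lambda=gK^k\subset\Ab^k$ with $g\in\GL_k(\Ab)$. Its covolume is $|\det g|$. Let $\Gamma\subset\Lambda$ be a $K$-subspace. By the Iwasawa decomposition, some automorphism of $\Ab^k$ preserving all $\|\cdot\|_v$ maps the $\Ab$-span of $\Gamma$ to a coordinate subspace. In this way, $\Gamma$ and $\Lambda/\Gamma$ become lattices. The covolume of $\Gamma$ is the height of the wedge product of any basis, and $\covol\Lambda=\covol\Gamma\cdot\covol(\Lambda/\Gamma)$.

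We say that $\Lambda$ is \emph{$r$-small} if it has a $K$-basis of vectors of height at most $r$. By Minkowski's theorem for ideles, there is a constant $C$ with the following property:
\begin{equation}\label{eq:rescale}
\text{if $0\ne x\in\Lambda$, $a\in\Ab^\times$ and $|a|\ge C\|x\|$, then $K^\times x$ meets $a\Bs$.}
\end{equation}
The next lemma is standard adelic geometry of numbers (compare \cite{BV83}).

\begin{lemma}\label{lem:lattices}
Let $\Lambda$ have a basis of heights at most $r_1,\dots,r_k$, with all $r_i\le r$. Let $a\in\Ab^\times$.
\begin{enumerate}
\item Each translate of $a\Bs$ contains $\ll\prod_i\max\{|a|,r_i\}/\covol\Lambda$ points of $\Lambda$.
\item If $|a|/r$ exceeds a suitable constant, then $a\Bs$ contains a fundamental domain for $\Lambda$. Consequently, an extension of two $r$-small lattices is $O(r)$-small.
\item The group of vectors in $\Lambda$ that are integral at all finite places surjects onto every $\FF_v^k$. It has a $\ZZ$-basis whose archimedean components have length $\ll r^{1/[K:\QQ]}$.
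\end{enumerate}
\end{lemma}

\begin{proof}
Let $F=F_\infty\times\prod_{v\nmid\infty}\Os_v$ be a bounded fundamental domain for $\Ab/K$. For any basis $u_1,\dots,u_k$, the set $\sum Fu_i$ is a fundamental domain for $\Lambda$.

(1) By \eqref{eq:rescale}, we may assume that $u_i\in a_i\Bs$. Here $a_i$ is obtained by multiplying the archimedean components of $a$ by one real number $\ge1$, and $|a_i|\asymp\max\{|a|,r_i\}$. Order the $u_i$ by decreasing $|a_i|$, and use orthonormal coordinates adapted to the resulting flag at each archimedean place. This shows that $a\Bs+\sum Fu_i$ has volume $\ll\prod|a_i|$. The fundamental domains attached to the points being counted are disjoint and lie in a translate of this set.

(2) The first claim follows by rescaling the $u_i$ with \eqref{eq:rescale}. For the second, rescale a basis of the quotient into $a\Bs$ with $|a|\asymp r$, lift it, and reduce the lifts modulo the sublattice.

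(3) Surjectivity is strong approximation. Rescale the $u_i$ to be integral and of length $\ll r^{1/[K:\QQ]}$, and multiply them by an integral basis of $K$. This gives short vectors spanning a subgroup of finite index, so a reduced basis of the whole group is short as well.
\end{proof}

We also use Weil's adelic form of the mean value formula of Siegel and Rogers \cite{Wei82}. For $k<d$ and measurable $\phi\ge0$ on $(\Ab^d)^k$, it states that
\[
\int_{\SL_d(\Ab)/\SL_d(K)}\ \sum_{\substack{u_1,\dots,u_k\in K^d\\\text{independent}}}\phi(gu_1,\dots,gu_k)\ddd g=\int_{(\Ab^d)^k}\phi(x)\ddd x.
\]
(The independent tuples form one orbit whose complement has codimension at least $2$, and both $\SL_d$ and the stabilizer have Tamagawa number $1$.) For a set $A$ of $d-1$ unmarked indices, we condition on $\det g$ and on the $t_i$ and obtain
\begin{equation}\label{eq:mean}
\EE\sum_{\substack{x_i\in\Lambda_i\ (i\in A)\\x_A\ne0}}\phi((x_i)_{i\in A})=e^{dy(A)}\int\phi(x)\ddd x.
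\end{equation}

\subsection{Ordering the columns}\label{sec:ordering}

Given $y$, relabel the indices so that $y_1\le\dots\le y_n$. From now on, the marked index of each block is its largest one. Let $J_\beta$ be the set of unmarked indices of $I_\beta$. The set $J_0:=\{1,\dots,d-1\}$ contains no marked index. Put
\[
N_j:=\begin{cases}e^{dy_j}&\text{if $j$ is unmarked,}\\e^{dy_j-y(I_\beta)}&\text{if $j$ is marked and $j\in I_\beta$,}\end{cases}\qquad N:=\prod_jN_j=e^{\Ly}.
\]
We will repeatedly use the following fact:
\begin{equation}\label{eq:transfer}
\text{if $x_i\in\Lambda_i\cap\Bs$, then $(t_i/t_j)x_i\in\Lambda_j$ has height at most $e^{y_i-y_j}$.}
\end{equation}

For unmarked $j$, put $\Gamma_j:=\Lambda_j$. This lattice has covolume $1/N_j$. Now let $j\in I_\beta$ be marked, and suppose that $x_{J_\beta}\ne0$. On $\prod\Lambda_i$, the minor $p_{I_\beta}$ takes values in $\eps_\beta K$. So the solutions $x_j\in\Lambda_j$ of $p_{I_\beta}(x)=\eps_\beta$ form a nonzero coset of
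\begin{equation}\label{eq:Gamma}
\Gamma_j:=\sum_{i\in J_\beta}K\cdot(t_i/t_j)x_i,\qquad\text{with}\qquad\covol\Gamma_j=\frac{\|x_{J_\beta}\|}{N_j}.
\end{equation}
In both cases, $x_j$ ranges over a coset of $\Gamma_j$ once the earlier columns are fixed. Finally, put
\[
\vartheta(x):=\min_{0\le\beta\le m}\|x_{J_\beta}\|.
\]
On $\Bs^n$, we have $\vartheta\le1$. Also, $\vartheta>0$ almost everywhere, since $d-1$ columns are dependent modulo $v$ with probability $O(q_v^{-2})$.

\subsection{Removing almost dependent columns}\label{sec:upper}

\begin{prop}\label{prop:upper}
There is a bounded function $\omega$ on $(0,1]$ with $\omega(\delta)\to0$ as $\delta\to0$ such that, for all $y$ and all admissible $\eps$,
\[
\EE|\{x\in\Xs^\circ\cap\Bs^n:\vartheta(x)\le\delta\}|\le\omega(\delta)N.
\]
In particular, $R(\Phi;y,\eps)\ll e^{\Ly}$.
\end{prop}

\begin{proof}
For $\beta\ge1$ and $j\in J_\beta$, let $W_j$ be the $\Ab$-span of the $x_i$ with $i\in J_\beta$ and $i<j$. It has codimension at least $2$. Let $\delta_j=\prod_v\delta_{j,v}$ be the height of $x_j$ in $\Ab^d/W_j$. For $x\in\Xs^\circ\cap\Bs^n$, Hadamard's inequality gives
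\begin{equation}\label{eq:deltas}
\prod_{j\in J_\beta}\delta_j=\|x_{J_\beta}\|,\qquad|\eps_\beta|_v\le\|x_{J_\beta}\|_v\le\delta_{j,v}\le1.
\end{equation}
Suppose that $m\ge1$. Fix $\sigma\in\{1,\frac12,\frac14,\dots\}$ and an index $j_0$. Consider the $x$ for which $\delta_{j_0}$ is the smallest of the $\delta_j$ and lies in $(\sigma/2,\sigma]$. With $\theta:=1/(4dn)$, we claim that their expected number is
\begin{equation}\label{eq:claim}
\ll\sigma^{\theta/2}N.
\end{equation}

\emph{Step 1: summation in an almost increasing order.} Let $Q\ge1$. Let $\prec$ be a total order on the indices that agrees with $<$ on each block, and for which $i\prec j$ implies $y_i\le y_j+\log Q$. Its first $d-1$ indices form a set $A$ of unmarked indices. Take $j\notin A$, and fix the lattices and the columns preceding $j$. Assume that these extend to one of our points $x$. The columns in $A\cup\{j\}$ are independent, so $\Lambda_j$ is $Q$-small by \eqref{eq:transfer}. We bound the number of choices for $x_j$.

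(a) If $j$ lies in no block, Lemma~\ref{lem:lattices}(1) gives $\ll Q^dN_j$ choices.

(b) If $j\in I_\beta$ is marked, then $\Gamma_j$ is $1$-small. By \eqref{eq:Gamma} and \eqref{eq:deltas}, there are $\ll N_j\prod_{i\in J_\beta}\delta_i^{-1}$ choices.

(c) If $j\in J_\beta$ with $\beta\ge1$, and $\sigma\le\sigma'\le1$, then the number of choices with $\delta_j\in(\sigma'/2,\sigma']$ is
\begin{equation}\label{eq:step}
\ll\sigma'Q^d(\log(2/\sigma))^sN_j.
\end{equation}
To prove this, let $\Gamma:=\Lambda_j\cap W_j$, which is $1$-small, and let $\overline\Lambda:=\Lambda_j/\Gamma$, which is $Q$-small. If there is any choice, then $\overline\Lambda$ has a basis of heights at most $\sigma',Q,\dots,Q$. By \eqref{eq:rescale} and Lemma~\ref{lem:lattices}(1), it contains
\begin{equation}\label{eq:lines}
\ll\sigma'Q^d/\covol\overline\Lambda
\end{equation}
lines of height at most $\sigma'$. Two possible images of $x_j$ on the same line differ by some $u\in K^\times$. By \eqref{eq:deltas} and admissibility, there are $O(1)$ possibilities for the valuations of $u$ outside $S$. For $v\in S$, we have $\sigma/2\le|u|_v\le2/\sigma$. By the $S$-unit theorem, there are $\ll(\log(2/\sigma))^s$ such $u$. Each image has $\ll1/\covol\Gamma$ lifts to $\Lambda_j\cap\Bs$. This proves \eqref{eq:step}.

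Now sum over the columns outside $A$, from the last to the first. The factor $\delta_j^{-1}$ arising in (b) depends only on $x_j$ and its predecessors. For $j\notin A$, it is absorbed by the factor $\sigma'$ in \eqref{eq:step}, and there are $O(\log(2/\sigma))$ dyadic values of $\sigma'$. For the columns in $A$, we apply \eqref{eq:mean}. Here we use that
\[
\int\delta_j^{-3/2}\ddd x_j\ll1,
\]
where $x_j$ ranges over the part of $\Bs$ on which $\delta_{j,v}\ge|\eps_\beta|_v$ for $v\notin S$. Indeed, the factors outside $S$ are bounded, and the integrals at $S$ converge because $W_j$ has codimension at least $2$. Altogether, the expected number of our points is
\begin{equation}\label{eq:basic}
\ll Q^{dn}(\log(2/\sigma))^{O(1)}N,
\end{equation}
and we gain a further factor $\sigma^{1/2}$ if $j_0\in A$.

\emph{Step 2: choice of the order.} Let $A_0$ consist of $j_0$ and the smaller indices of its block, so that $|A_0|\le d-1$.

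Suppose first that $e^{y_i-y_{j_0}}>\sigma^\theta$ for all $i\notin A_0$. Move $A_0$ to the front, leaving the order unchanged otherwise. Step~1 applies with $Q=\sigma^{-\theta}$ and $j_0\in A$. Since $Q^{dn}\sigma^{1/2}=\sigma^{1/4}$, we obtain \eqref{eq:claim}.

Otherwise, $e^{y_i-y_{j_0}}\le\sigma^\theta$ for some $i\notin A_0$. We use the natural order, with $Q=1$. If $j_0\in A$, we gain $\sigma^{1/2}$ and are done. If not, consider (c) for $j=j_0$ and $\sigma'=\sigma$. The columns in $A_0\cup\{i\}$ are independent, because $x\in\Xs^\circ$. By \eqref{eq:transfer}, $\overline\Lambda$ has a basis of heights at most $\sigma,\sigma^\theta,1,\dots,1$. This improves \eqref{eq:lines}, and hence \eqref{eq:basic}, by a factor $\sigma^\theta$. So \eqref{eq:claim} holds in all cases.

\emph{Step 3: conclusion.} By \eqref{eq:claim}, the points with some $\delta_j\le\sigma_0$ contribute $\ll\sigma_0^{\theta/2}N$. For the other points, and for all points if $m=0$, use the natural order. As in (a) and (b), each $x_j$ with $j\ge d$ has $\ll_{\sigma_0}N_j$ choices. If $\delta<\sigma_0^d$, then $\vartheta(x)\le\delta$ forces $\|x_{J_0}\|\le\delta$. By \eqref{eq:mean}, these points contribute
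\[
\ll_{\sigma_0}N\vol\{(x_1,\dots,x_{d-1})\in\Bs^{d-1}:\|x_{J_0}\|\le\delta\}.
\]
This volume tends to $0$ with $\delta$. Letting $\delta\to0$ and then $\sigma_0\to0$ shows that $\omega(\delta)\to0$. The same estimates with $\sigma_0=1/2$ and no condition on $x_{J_0}$ show that $\omega$ can be taken bounded.
\end{proof}

\subsection{Removing the conditions at large primes}\label{sec:sieve}

Put $\ell:=\log B$. By Lemma~\ref{lem:geometry}(1), the $y$ in Proposition~\ref{prop:parameterization} satisfy $|y_i|\ll\ell$, and we assume this from now on. Fix $\eta>0$. We call $y$ \emph{regular} if
\[
y(I)\ge\eta\ell\quad\text{for all }I,\qquad|y_i-y_j|\ge\eta\ell\quad\text{for all }i\ne j.
\]
Until Section~\ref{sec:completion}, $o(1)$ refers to $B\to\infty$ and is uniform in regular $y$.

\begin{lemma}\label{lem:small}
Let $y$ be regular, and let $x\in\Xs\cap\Bs^n$ satisfy $\vartheta(x)>\delta$. For every $j\ge d$, the lattice $\Gamma_j$ is $r$-small, where $r:=C_\delta e^{-\eta\ell}$ for a suitable constant $C_\delta$. Moreover, $\covol\Gamma_j\asymp_\delta1/N_j$.
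\end{lemma}

\begin{proof}
For marked $j$, this follows from \eqref{eq:transfer} and \eqref{eq:Gamma}. For unmarked $j$, the vectors $(t_i/t_j)x_i$ with $i\in J_0$ span an $e^{-\eta\ell}$-small sublattice of $\Lambda_j$. The quotient has rank one and covolume
\[
\frac{e^{-dy_j}}{\|x_{J_0}\|e^{y(J_0)-(d-1)y_j}}=\frac{e^{-y(J_0\cup\{j\})}}{\|x_{J_0}\|}\le\frac{e^{-\eta\ell}}{\delta}.
\]
Now apply Lemma~\ref{lem:lattices}(2).
\end{proof}

\begin{prop}\label{prop:sieve}
Let $y$ be regular, let $\delta>0$, and let $z$ be sufficiently large in terms of $\delta$. Consider the $x\in\Xs\cap\Bs^n$ with $\vartheta(x)>\delta$.
\begin{enumerate}
\item The expected number of those outside $\Xs^\circ$ is $o(N)$.
\item The expected number of those that are degenerate modulo some $v$ with $q_v>z$ is $\ll_\delta(z^{-1}+o(1))N$.
\end{enumerate}
\end{prop}

\begin{proof}
Implied constants may depend on $\delta$. By Lemmas~\ref{lem:lattices}(1) and~\ref{lem:small}, each $x_j$ with $j\ge d$ has $\ll N_j$ choices once the earlier columns are fixed. In view of \eqref{eq:mean}, a saving in one such step gives the same saving in total.

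We obtain savings as follows. Let $\Gamma'\subset\Gamma_j$ be an $r$-small sublattice. Let $u$ be one of the $O(1)$ generators provided for $\Gamma'$ by Lemma~\ref{lem:lattices}(3), and put $F:=\lfloor r^{-1/[K:\QQ]}\rfloor$. Suppose that a set $\Es$ of choices for $x_j$ meets each progression
\begin{equation}\label{eq:progression}
\{\xi+ku:k=1,\dots,F\}
\end{equation}
in $O(\ell)$ points. All $\xi$ for which the intersection is nonempty lie in a coset of $\Gamma_j$ and in a fixed multiple of $\Bs$, so there are $\ll N_j$ of them. Counting the pairs $(\xi,k)$ with $\xi+ku\in\Es$ gives
\begin{equation}\label{eq:saving}
|\Es|\ll\ell N_j/F=o(N_j).
\end{equation}

(1) Choose $I$ with $p_I(x)=0$ such that $j:=\max I$ is minimal. Then $x_{I\setminus\{j\}}\ne0$, by minimality if $j>d$, and since $x_{J_0}\ne0$ if $j=d$. The coset over which $x_j$ ranges spans $\Lambda_j$. So $p_I$ is an affine function on it that is not identically zero. As it has a zero, it is nonconstant along some generator $u$ of $\Gamma'=\Gamma_j$. It then vanishes at most once on \eqref{eq:progression}, and \eqref{eq:saving} applies.

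(2) By (1), we may assume that $x\in\Xs^\circ$. We take $z>1/\delta$ so large that the $\eps_\beta$ are units at all $v$ with $q_v>z$. At these places, every $x_{J_\beta}$ with $0\le\beta\le m$ is nonzero modulo $v$.

Suppose first that $z<q_v\le1/r$. By Lemma~\ref{lem:lattices}(1), there are $\ll q_v^{-\rk\Gamma_j}N_j$ choices for $x_j$ in a given class modulo $v$. Together with \eqref{eq:mean}, this shows that each point of $Y_\eps(\FF_v)$ accounts for $\ll q_v^{-(dn-m)}N$ of our points on average. Scaling columns preserves degeneracy and permutes the $Y_\eps$ with $\eps\in(\FF_v^\times)^m$ transitively. So $Y_\eps(\FF_v)$ has $\ll q_v^{dn-m-2}$ degenerate points. The total for these places is $\ll N\sum_{q_v>z}q_v^{-2}\ll N/z$.

Now let $q_v>1/r$, so that the characteristic of $\FF_v$ exceeds $F$. Suppose that $x$ is degenerate modulo $v$. We will find a set $C$ with $j:=\max C\ge d$, a set $I\subset\{1,\dots,j\}$, and an $r$-small sublattice $\Gamma'\subset\Gamma_j$ with the following properties. Here $W\subset\FF_v^d$ is the span of the reductions of the columns in $C\setminus\{j\}$.
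\begin{itemize}
\item $p_I(x)$ vanishes modulo $v$, and it is unchanged when $x_j$ is translated by $\Gamma'$.
\item $W$ contains the reduction of $x_j$, but not the reduction of $\Gamma'$.
\end{itemize}

If some $d-1$ columns are dependent modulo $v$, let $C$ be a minimal dependent set among them. Then $j\ge d$ and $\dim W\le d-2$. Let $J:=J_\beta$ if $j$ is the marked index of $I_\beta$, and $J:=J_0$ otherwise. For some $i\in J$, the reduction of $x_i$ lies outside $W$. Take $\Gamma':=K\cdot(t_i/t_j)x_i$, and any $I\subset\{1,\dots,j\}$ containing $C\cup\{i\}$.

Otherwise, let $C$ index $d+1$ columns that lie in a hyperplane modulo $v$. This hyperplane is $W$. Take $I:=C\setminus\{j\}$ and $\Gamma':=\Gamma_j$. For unmarked $j$, the reduction of $\Gamma_j$ is the whole space. For marked $j$, it is a hyperplane that does not contain the reduction of $x_j$, so it differs from $W$.

Fix the columns before $j$. There are $O(1)$ possibilities for $C$, $I$, $\Gamma'$ and a generator $u$ of $\Gamma'$. For each of them, let $\Es$ be the set of $x_j$ that arise above for some $v$ at which the reduction of $u$ lies outside $W$. By Lemma~\ref{lem:lattices}(3), these sets cover all cases. On a progression \eqref{eq:progression} that meets $\Es$, the minor $p_I$ is constant. By \eqref{eq:minors}, it vanishes modulo at most $y(I)/\log2\ll\ell$ places. For each of these places, at most one member of the progression reduces into $W$. So \eqref{eq:saving} applies again.
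\end{proof}

\section{Estimation of the main contribution}\label{sec:main}

\subsection{Local densities}

Write $x=(x',x'')$, where $x'$ consists of the unmarked columns and $x''$ of the marked ones. If all $x_{J_\beta}\ne0$, the equations of $Y_\eps$ confine $x''$ to a product $E_\eps(x')$ of affine hyperplanes. We give it the measure induced by the norms. Then
\begin{equation}\label{eq:leray}
\int\phi\ddd\mu_{\eps,v}=\int\prod_{\beta=1}^m\|x_{J_\beta}\|_v^{-1}\int_{E_\eps(x')}\phi(x',x'')\ddd x''\ddd x'.
\end{equation}
For $\eps\in(\Ab^\times)^m$, let $\mu_\eps:=\prod_v\mu_{\eps_v,v}$. The product converges, since for unit $\eps_v$ the scheme $Y_{\eps_v}$ is the product of $\SL_d^m$ and an affine space.

\begin{lemma}\label{lem:densities}
\leavevmode
\begin{enumerate}
\item For finite $T$ and continuous $\phi$ of compact support on $M(K_T)$, the integral of $\phi$ against $\prod_{v\in T}\mu_{\eps_v,v}$ is continuous in $\eps_T\in K_T^m$.
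\item Uniformly in admissible $\eps$, we have $\mu_\eps(\Bs^n)\ll1$. The part of $\Bs^n$ with $\vartheta\le\delta$ has measure tending to $0$ with $\delta$. The part that is degenerate modulo some $v$ with $q_v>z$ has measure $\ll1/z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\prod_\beta\|x_{J_\beta}\|_v^{-1}$ is locally integrable. Indeed, it is a product of inverse distances from successive columns to subspaces of codimension at least $2$. So (1) follows from \eqref{eq:leray} by dominated convergence.

On $Y_\eps(\Ab)\cap\Bs^n$, we have $\|x_{J_\beta}\|_v\ge|\eps_\beta|_v$. Hence the image of $\mu_\eps|_{\Bs^n}$ under $x\mapsto x'$ has density $\ll\prod_{v\in S}\prod_\beta\|x_{J_\beta}\|_v^{-1}$. This function is integrable and independent of $\eps$, which gives the first two claims of (2). For large $q_v$, the measure $\mu_{\eps_v,v}$ gives equal mass to all points of $Y_\eps(\FF_v)$. A proportion $O(q_v^{-2})$ of them is degenerate, which gives the last claim.
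\end{proof}

\subsection{Replacing sums by integrals}

\begin{prop}\label{prop:main}
For each test function $\Phi$, we have
\[
R(\Phi;y,\eps)=e^{\Ly}\left(\int\Phi\ddd\mu_\eps+o(1)\right),
\]
uniformly in regular $y$ and admissible $\eps$.
\end{prop}

\begin{proof}
We first modify $\Phi$ in three steps. Each step changes $R/N$ and $\int\Phi\ddd\mu_\eps$ by an amount that can be made arbitrarily small for large $B$.

Let $T\supset S$ be a large finite set of places. It contains the ramified places and those at which an admissible $\eps$ can fail to be a unit. First, we approximate $\Phi$ uniformly by a function that, on $Y_\eps(\Ab)$, is the product of a continuous function $\Phi_T$ of compact support on $M(K_T)$ and the indicator function of $\prod_{v\notin T}M^{\mathrm s}(\Os_v)$. We keep the support inside $\Bs^n$. This is allowed by Proposition~\ref{prop:upper} and Lemma~\ref{lem:densities}(2).

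Second, after enlarging $T$, we replace $M^{\mathrm s}(\Os_v)$ by $M(\Os_v)$ for $v\notin T$. Since unstable matrices are degenerate, this is allowed by Propositions~\ref{prop:upper} and~\ref{prop:sieve}(2) and Lemma~\ref{lem:densities}(2).

Third, we fix a small $\delta>0$ and impose the condition $\|x_{J_0}\|>\delta$. We also multiply $\Phi_T$ by a continuous cutoff with values in $[0,1]$. It equals $1$ if $\|x_{J_\beta}\|_v\ge\delta$ for all $\beta\ge1$ and $v\in T$, and it vanishes if one of these numbers is at most $\delta/2$. This only affects points with $\vartheta\le\delta$, so it is allowed as well.

On $Y_\eps(\Ab)\cap\Bs^n$, we have
\begin{equation}\label{eq:primitive}
\|x_{J_\beta}\|_v=1\qquad(\beta\ge1,\ v\notin T).
\end{equation}
Hence all remaining points satisfy $\vartheta>(\delta/2)^{|T|}$. By Proposition~\ref{prop:sieve}(1), we may sum over $\Xs$ instead of $\Xs^\circ$. From now on, $T$ and $\delta$ are fixed.

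\emph{The marked columns.} Fix $x'$ satisfying \eqref{eq:primitive}. By Lemmas~\ref{lem:small} and~\ref{lem:lattices}(2), the lattices $\Gamma_j$ have fundamental domains in any prescribed neighborhood of $0$ once $B$ is large. The summand is uniformly continuous in $x''$, so the sum over $x''$ is a Riemann sum. By \eqref{eq:Gamma}, it equals
\[
\big(\Psi_\eps(x'_T)+o(1)\big)\prod_{j\text{ marked}}N_j,
\]
where
\[
\Psi_\eps(x'_T):=\prod_{v\in T}\prod_{\beta=1}^m\|x_{J_\beta}\|_v^{-1}\int_{E_{\eps_T}(x'_T)}\Phi_T(x'_T,x''_T)\ddd x''_T.
\]
The expected number of $x'$ is $\ll\prod_{j\text{ unmarked}}N_j$, so the errors add up to $o(N)$. Because of the cutoff, $\Psi_\eps(x'_T)$ is continuous and compactly supported as a function of $(\eps_T,x'_T)$. In particular, the functions $\Psi_\eps$ are uniformly equicontinuous.

\emph{The unmarked columns.} We apply Proposition~\ref{prop:sieve}(2) to the $n-m$ unmarked columns, with no blocks. It allows us to impose \eqref{eq:primitive} only for $q_v\le z$, at a cost of $O(N/z)+o(N)$. The summand is then uniformly continuous in the unmarked $x_j$ with $j\ge d$. By Lemmas~\ref{lem:small} and~\ref{lem:lattices}(2), each sum over such an $x_j$ is $N_j$ times the corresponding integral, up to $o(N_j)$. For $x_1,\dots,x_{d-1}$, we use \eqref{eq:mean}. Letting $z\to\infty$, we find that the expected value of our sum is
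\[
N\int_{\substack{x'\in\Bs^{n-m},\ \|x_{J_0}\|>\delta\\\eqref{eq:primitive}}}\Psi_\eps(x'_T)\ddd x'+o(N).
\]
By \eqref{eq:leray}, this integral is the $\mu_\eps$-integral of the modified test function.
\end{proof}

\subsection{Completion of the proof}\label{sec:completion}

\begin{prop}\label{prop:smoothed}
For each test function $\Phi$, we have
\[
N^*(\Phi;B)=\left(\alpha\int\Phi\ddd\nu+o(1)\right)B(\log B)^{b-1}.
\]
\end{prop}

\begin{proof}
We start from Proposition~\ref{prop:parameterization}. For $v\in S$, put $z_{\beta,v}:=-\log|\eps_\beta|_v$. Given $y$ and $\eps^S$, an admissible $\eps$ satisfies
\begin{equation}\label{eq:simplex}
z_{\beta,v}\ge0,\qquad\sum_{v\in S}z_{\beta,v}=y(I_\beta)+\log|\eps_\beta^S|=y(I_\beta)+O(1).
\end{equation}
So the admissible $\eps$ for a given $y$ have measure $\ll\ell^{m(s-1)}$.

Each slice $\Ly=\mathrm{const}$ of our domain has diameter $O(\ell)$. None of the linear forms $y(I)$ and $y_i-y_j$ is proportional to $\Ly$. Hence the irregular part of a slice has volume $\ll\eta\ell^{n-1}$. By Proposition~\ref{prop:upper}, the irregular $y$ contribute $\ll\eta B\ell^{b-1}$.

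For regular $y$, we apply Proposition~\ref{prop:main}. By Lemma~\ref{lem:densities} and the first approximation in the previous proof, $\int\Phi\ddd\mu_\eps$ is bounded. As $\min z_{\beta,v}\to\infty$, it converges uniformly to the same integral with $\mu_{\eps_v,v}$ replaced by $\mu_{0,v}$ for all $v\in S$. Since $y(I_\beta)\ge\eta\ell$, the part of \eqref{eq:simplex} on which some $z_{\beta,v}$ stays bounded has measure $o(\ell^{m(s-1)})$.

For each $\beta$, we use the equation in \eqref{eq:simplex} to eliminate $z_{\beta,v}$ at one archimedean place. The other $s-1$ coordinates fill a simplex of side $y(I_\beta)+O(1)$. Each $v\in S$ contributes the density $c_v/\lambda_v$, exactly at archimedean places and asymptotically at finite ones. Outside $S$, integrating $\mu_{\eps_v,v}$ against $\prod_\beta\mathrm d\eps_{\beta,v}/|\eps_\beta|_v$ gives $\mathrm dx_v/|p_{I_1}\cdots p_{I_m}|_v$. In view of \eqref{eq:nu}, we obtain
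\[
\int R(\Phi;y,\eps)\ddd\eps=e^{\Ly}\left(\prod_{\beta=1}^m\frac{y(I_\beta)^{s-1}}{(s-1)!}\int\Phi\ddd\nu+o(\ell^{m(s-1)})\right).
\]

We integrate over $y$ and restore the irregular $y$ in the main term, at a cost of $O(\eta B\ell^{b-1})$. By homogeneity and \eqref{eq:alpha}, the map $y\mapsto u=\Ly$ sends the measure
\[
d\prod_{\beta=1}^m\frac{y(I_\beta)^{s-1}}{(s-1)!}\ddd y_1\cdots\ddd y_n
\]
on $\Cs$ to $\alpha u^{b-1}\mathrm du$. Since $\int_0^\ell e^uu^{b-1}\ddd u\sim B\ell^{b-1}$, the result follows by letting $\eta\to0$.
\end{proof}

\begin{proof}[Proof of the Theorem]
There is a continuous function $\kappa\ge0$ on $M^{\mathrm s}(\Ab)$, with compact support contained in $\Bs^n$, such that $\int_{G(\Ab)}\kappa(\gamma x)\ddd\gamma=1$ for all $x$. We construct it as a product. At almost all places, $\pi$ extends to a torsor over a projective model, and we take the indicator function of $M^{\mathrm s}(\Os_v)$. At the other places, we use local sections of $\pi$ and a partition of unity on the compact space $X(K_v)$, and we move the support into the unit ball by a scalar. Finally, we multiply by a constant.

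We may assume that $f\ge0$. Then $\Phi:=\kappa\cdot(f\circ\pi)$ is a test function. By \eqref{eq:height}, the sum in the Theorem equals
\[
\sum_{P\in V(K)}\int_{h(\gamma x_P)e^{\langle L,y(\gamma)\rangle}\le B}\Phi(\gamma x_P)\ddd\gamma.
\]
Given $\eta>0$, write $\Phi$ as a finite sum of test functions $\Phi_i$ such that $h_i\le h\le(1+\eta)h_i$ on the support of $\Phi_i$, for suitable constants $h_i>0$. Our sum lies between
\[
\sum_iN^*\Big(\Phi_i;\frac B{(1+\eta)h_i}\Big)\qquad\text{and}\qquad\sum_iN^*\Big(\Phi_i;\frac B{h_i}\Big).
\]
We apply Proposition~\ref{prop:smoothed} and let $\eta\to0$. The leading constant is $\alpha\int\Phi h^{-1}\ddd\nu$, which equals $\alpha\int f\ddd\tau_H$ by \eqref{eq:quotient}.

For a model $\Ufr$, the set $\prod_{v\notin S}\Ufr(\Os_v)$ is compact and open in $U(\Ab^S)$. Its indicator function gives the second statement. If this set is nonempty, it has positive measure. The measures $\tau_{Z,v}$ are nonzero by Lemma~\ref{lem:geometry}(2), so $c>0$.
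\end{proof}

\section{The expected asymptotic formula}\label{sec:expected}

We compare our result with the prediction of \cite[\S2.5]{Wil24}, which is stated for $S$ equal to the set of archimedean places; see also \cite[\S6]{San23} and \cite[\S5]{BD25}. If $D$ has singular components, the invariants are formed on the open set where $D$ has strict normal crossings.

The classes $e_{I_\beta}$ are linearly independent, so $U$ has no nonconstant invertible functions. The group $\Pic U$ is the character group of $G_0$. It is free of rank $n-m$, also over $\overline K$, with trivial Galois action. Hence \eqref{eq:tau} is the predicted Tamagawa measure; the usual power of the discriminant is contained in our local measures. At almost all $v$, the density of the integral points is
\[
\left(1-\frac1{q_v}\right)^{n-m}\frac{|\Ufr(\FF_v)|}{q_v^{\dim X}}.
\]

By Lemma~\ref{lem:geometry}(2), the Clemens complex at each $v\in S$ is a single simplex with $m$ vertices. The predicted exponent of $\log B$ is therefore $\rk\Pic U+ms-1=b-1$.

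The divisor class group attached to the unique maximal face is the quotient of $\Pic X\oplus\bigoplus_{\beta,v}\ZZ e_{\beta,v}$ by the relations $e_{I_\beta}=\sum_{v\in S}e_{\beta,v}$. Its effective cone is generated by the $e_I$ and the $e_{\beta,v}$. The dual cone is
\[
\Big\{(y,z):y\in\Cs,\ z_{\beta,v}\ge0,\ \sum_{v\in S}z_{\beta,v}=y(I_\beta)\Big\}.
\]
The predicted cone constant is $1/(b-1)!$ times the integral of $e^{-\Ly}$ over this cone, with the measure normalized by the dual lattice. Integrating over $z$ gives \eqref{eq:alpha}. So the Theorem agrees with the prediction.

Finally, we evaluate $\alpha$ for $d=2$ and $s=1$. In this case, $\Cs$ is the union of the positive orthant and the $n$ cones on which $0\le-y_i\le y_j$ for all $j\ne i$. The integrals of $e^{-\Ly}$ over these pieces are
\[
\frac1{L_1\cdots L_n}\qquad\text{and}\qquad\frac1{L_1\cdots L_n}\cdot\frac{L_i}{2(n-m-L_i)},
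\]
respectively. Therefore,
\[
\alpha=\frac{2^{2m+1-n}}{(n-1)!}\left(1+\frac m{n-m-1}+\frac{n-2m}{n-m-2}\right).
\]
For the quintic del Pezzo surface, this gives $1/144$ for the empty boundary, as in \cite{Bre02}, and $17/576$ for one line, as in \cite{BD25}. For two intersecting lines, it gives $1/8$.

\end{document}
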